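# EFFECT OF MEAN ON VARIANCE ESTIMATION: THE MINIMAX RATE OVER EVERY SYMMETRIC CONVEX CLASS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study estimation of the noise variance in Gaussian regression when the mean vector is only known to lie in a closed symmetric convex set $K\subset\mathbb R^n$. For every such set, the minimax rate is determined up to powers of $\log n$. It equals a modulus defined through the covariance matrices of those priors on $K$ that satisfy a Poincaré inequality after Gaussian smoothing. The modulus is evaluated for all symmetric norm balls and for Besov and total variation classes. It is not determined by the difficulty of estimating the mean. Under an $\ell_1$ constraint, a nearly parametric rate is attainable up to radius $n^{2/3}$ for a generic well-conditioned design, but only up to radius $n^{1/2}$ for an orthogonal design.

## 1. Introduction

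Consider the regression model

$$y_i=\theta_i+\sigma z_i,\qquad i=1,\dots,n,\tag{1}$$

where $n\ge3$, the $z_i$ are independent $N(0,1)$ variables, and $1\le\sigma^2\le2$. The mean vector $\theta=(f(x_1),\dots,f(x_n))$ belongs to a nonempty closed convex set $K=-K$, which may be unbounded. This covers every fixed design combined with every seminorm constraint on $f$. The quantity of interest is the minimax risk

$$R(K)=\inf_{\hat\sigma^2}\ \sup_{\theta\in K,\ 1\le\sigma^2\le2}E(\hat\sigma^2-\sigma^2)^2 .$$

How much does an unknown mean cost in variance estimation? Hall and Carroll (1989) studied this question for $\alpha$-Hölder means, and their answer was the squared risk of estimating the mean, $n^{-4\alpha/(2\alpha+1)}$. Wang, Brown, Cai and Levine (2008) showed that the correct cost for an equispaced design is $n^{-4\alpha}$. They used differences for the upper bound and moment matching for the lower bound.

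Later work has proceeded one class at a time. Cai, Levine and Wang (2009) treated multivariate grids. Random designs were studied by Shen, Gao, Witten and Han (2020), Aronow and Lopatto (2026) and Dobriban, Mukherjee, Robins and Wang (2026). Comminges, Collier, Ndaoud and Tsybakov (2021) treated sparse means, and Kotekal (2024) bounded means. Shen (2026) considered random signals of low covering complexity or with strongly log-concave laws. General characterizations over convex classes are known for linear functionals (Donoho and Liu, 1991) and for the mean itself (Neykov, 2023). To our knowledge there has been none for the variance.

The present paper gives one. Throughout, $Z,Z',Z_1,\dots$ are standard normal vectors, independent of everything else unless stated otherwise. A random vector $X$ has *Poincaré constant* $C$ if $\operatorname{Var}g(X)\le CE|\nabla g(X)|^2$ for all locally Lipschitz $g$. Call a random vector $\xi$ **diffuse** if $\xi+Z$ has Poincaré constant 2. Define

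$$\mathcal C(K)=\{\operatorname{Cov}(\xi):\ \xi\text{ is diffuse and }\xi\in K\text{ a.s.}\},$$

$$\tau(K)=\sup\{t:\ \|\Sigma_1-\Sigma_0-tI_n\|_F\le1\text{ for some }\Sigma_0,\Sigma_1\in\mathcal C(K)\},\tag{2}$$

where $\|\cdot\|_F$ is the Frobenius norm. Always $n^{-1/2}\le\tau(K)\le2$. We shall show that, with absolute constants $c,C>0$,

$$c\,\frac{\tau(K)^2}{\log^8n}\ \le\ R(K)\ \le\ C\,\tau(K)^2\log^7n\qquad\text{for every }K.\tag{3}$$

This result has two implications. First, only second moments need to be matched. Once two diffuse priors imitate a change of variance at the level of covariances, the higher moments can be matched at a logarithmic cost. Conversely, every way of hiding a change of variance produces such a pair.

Second, the rate depends on more than the size of $K$. We exhibit two classes that differ by a linear map of condition number less than 2, and whose risks are $n^{-2/3}$ and $n^{-1}$ up to logarithms.

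Sections 2 and 3 state the upper and lower bounds and describe the ideas behind them. Section 4 discusses their interpretation and scope. Section 5 evaluates $\tau(K)$ in examples, and Section 6 contains the proofs.

## 2. Upper bound

Write $\gamma_a=N(0,aI_n)$. The *overlap* of two laws is $1-\mathrm{TV}$, where TV is the total variation distance. The letters $c,C$ denote positive absolute constants that may change from line to line.

**Theorem 1.** *For every closed symmetric convex $K\subset\mathbb R^n$, $R(K)\le C\tau(K)^2\log^7n$.*

The estimator compares candidate variances by pairwise tests. The existence of good tests follows from the next result.

**Proposition 1.** *Let $0<t\le1$ and $\ell\ge\log n$. Suppose that $\pi_0,\pi_1$ are finitely supported laws on $K$ such that $\pi_0*\gamma_{1+t}$ and $\pi_1*\gamma_1$ have overlap at least $e^{-\ell}$. Then $t\le C\ell^{7/2}\tau(K)$.*

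The priors here are arbitrary, and diffuse priors must be extracted from them. The main tool is a decomposition that can be computed from a noisy observation. Let $W_2$ denote the quadratic Wasserstein distance. Call a finitely supported law $\nu$ *regular* if

$$W_2^2(\rho,\nu*\gamma_2)\le48\,\mathrm{KL}(\rho\,\|\,\nu*\gamma_2)\qquad\text{for all laws }\rho.\tag{4}$$

**Lemma 1.** *Let $\vartheta$ have a finitely supported law $\nu$ on $\mathbb R^n$. Let $k\ge1$ be an integer, $S=1+144k(k+1)^2$ and $X=\vartheta+S^{-1/2}Z$. There are a finite-valued randomized function $U$ of $X$, and regular laws $\nu_u^*$ on the support of $\nu$, such that the conditional laws $\nu_u=\mathcal L(\vartheta\mid U=u)$ satisfy*

$$E\,\mathrm{TV}(\nu_U,\nu_U^*)\le\{2n(k+1)e^{-k}\}^{1/2}.$$

**Remark 1.** Eldan (2020) and El Alaoui and Montanari (2022) decompose a measure by a Gaussian observation and control the covariances of the components. Lemma 1 gives a transport inequality for the smoothed components, with exponentially small error.

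Its proof starts from the information bottleneck (Witsenhausen and Wyner, 1975; Tishby, Pereira and Bialek, 1999) and its link with strong data processing (Anantharam, Gohari, Kamath and Nair, 2013). Klartag and Ordentlich (2024) relate strong data processing under the heat flow to functional inequalities. Polyanskiy and Wu (2016) compare entropies through $W_2$, as we do. The new step is that an optimal bottleneck can be imitated from noisy data, and that repeated imitation converges geometrically.

## 3. Lower bound

**Theorem 2.** *For every closed symmetric convex $K\subset\mathbb R^n$, $R(K)\ge c\,\tau(K)^2\log^{-8}n$.*

Theorems 1 and 2 together give (3). The construction behind Theorem 2 hides general changes of covariance, including changes in a variance function.

**Proposition 2.** *Let $\Sigma_0,\Sigma_1\in\mathcal C(K)$, and let $\Delta$ be a symmetric matrix with $\|\Sigma_1-\Sigma_0-\Delta\|_F\le1$. Put $\varepsilon_n=(12800\lceil\log n\rceil^4)^{-1}$. There are laws $\pi_0,\pi_1$ on $K$ such that*

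$$\mathrm{TV}\big(\pi_0*N(0,2I_n),\ \pi_1*N(0,2I_n-\varepsilon_n\Delta)\big)\le\tfrac12 .$$

Since $K$ has no product structure, moments cannot be matched coordinate by coordinate. We instead take weighted sums of about $\log n$ independent copies of each diffuse vector. The weights move along a path that changes their sum of squares and fixes their higher even power sums.

**Lemma 2.** *For each $N\ge2$ there are smooth functions $x_1,\dots,x_N$ on $[-1/400,1/400]$ such that $x_j(0)=j^2$, $|x_j-j^2|\le1/4$, $|\dot x_j|\le100$, and*

$$\sum_j\dot x_j=1,\qquad\sum_j\dot x_j\,x_j^i=0\quad(1\le i\le N-1).$$

The unmatched terms are controlled by the iterated Stein kernels of Courtade, Fathi and Pananjady (2019) and Fathi (2021). We prove the version needed here. Tensors carry the Hilbert–Schmidt norm.

**Lemma 3.** *Let $X\in\mathbb R^n$ be symmetric with Poincaré constant 1. There are tensors $\Psi_m(X)$ of order $m$, with $E\|\Psi_m\|^2\le n$, whose means $c_m$ vanish for odd $m$ and satisfy $c_2=\operatorname{Cov}(X)$. For every $M\ge2$ and every smooth $g$ with bounded derivatives,*

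$$E\langle X,\nabla g(X)\rangle=\sum_{m<M}\langle c_m,E\nabla^mg(X)\rangle+E\langle\Psi_M(X),\nabla^Mg(X)\rangle .$$

**Remark 2.** Some logarithmic loss in Theorem 2 is unavoidable. For $K=[-1,1]^n$ we have $\tau(K)\ge c$, whereas $R(K)\le C(\log\log n/\log n)^2$ for large $n$ (Kotekal, 2024). We do not claim that the powers in (3) are optimal.

## 4. Discussion

The modulus can be bounded from both sides without constructing estimators or computing likelihoods. Every 1-Lipschitz function of a standard normal vector is diffuse, which gives lower bounds. For upper bounds, (2) implies that every symmetric matrix $A$ with $\operatorname{tr}A=1$ satisfies

$$\tau(K)\le\|A\|_F+\sup_{\Sigma_0,\Sigma_1\in\mathcal C(K)}\operatorname{tr}A(\Sigma_1-\Sigma_0).\tag{5}$$

Three choices of $A$ are instructive.

The choice $A=I_n/n$ corresponds to the residual method. Let $M(K)$ be the minimax value of $E|\hat\theta-\theta|^2$ over $K$ when $\sigma^2=2$. Section 6.5 shows that

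$$\tau(K)\le n^{-1/2}+8M(K)/n.\tag{6}$$

For Hölder classes, the square of the last term is the rate of Hall and Carroll. Their rule is therefore always valid as an upper bound.

Taking $A$ proportional to a projection onto differences corresponds to the method of Wang, Brown, Cai and Levine. It uses directions in which the mean has little room to vary.

Finally, $A$ may be indefinite, so that different parts of the mean cancel. Dicker (2014) used such quadratic forms for random designs. Part (c) of Corollary 1 below shows that they can change the minimax exponent for a fixed design and a worst-case mean.

The scope of (3) should be stated plainly. The errors are Gaussian, and $K$ is symmetric. The estimator uses minimax tests and is not claimed to be efficiently computable. The variance is constant, which isolates the effect of the mean. A known error covariance shape reduces to this case by whitening. For unknown variance functions, Proposition 2 gives lower bounds, but we do not prove a matching upper bound.

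## 5. Examples

Write $a_n\approx b_n$ if, for large $n$, both $a_n/b_n$ and $b_n/a_n$ are bounded by a fixed power of $\log n$.

For the third example, let $B$ be a symmetric matrix with zero diagonal and off-diagonal entries $\pm(8\sqrt n)^{-1}$. Assume that

$$\|B\|_{op}\le\tfrac12,\qquad\|B_{JJ}\|_{op}\le C\sqrt{|J|\log n/n}\quad\text{for all }J\subset\{1,\dots,n\}.\tag{7}$$

Independent random signs satisfy (7) with probability tending to one. The first condition is the usual norm bound for Wigner matrices. The second follows from Hoeffding's inequality, a net argument and a union bound.

**Corollary 1.**

(a) *If $K$ is invariant under permutations and sign changes of the coordinates, then*

$$R(K)\approx\max\Big\{n^{-1},\ \Big(\sup_{\theta\in K}\frac1n\sum_i\min(\theta_i^2,1)\Big)^2\Big\}.$$

(b) *Index the coordinates by $\{1,\dots,m\}^d$, so that $n=m^d$. Let $0<\alpha\le1$ and $1\le p\le\infty$. Let $K$ be the discrete Besov class defined by*

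$$\Big(\frac1n\sum_x|\theta(x+h)-\theta(x)|^p\Big)^{1/p}\le(|h|/m)^\alpha\quad\text{for all }h\in\mathbb Z^d,$$

*where the sum is over those $x$ for which both points lie in the grid. Then*

$$R(K)\approx\max\{n^{-1},\ n^{-2\alpha\min(p,2)/d}\}.$$

(c) *Let $\Lambda=(I_n+B)^{-1/2}$ with $B$ as in (7), and let $K=\{\Lambda\beta:\|\beta\|_1\le k\}$ for an integer $\sqrt n\le k\le n$. Then*

$$R(K)\approx\max\{n^{-1},\ (k/n)^3\}.$$

In (b), the case $p=\infty$, $d=1$ recovers the term $n^{-4\alpha}$, and $p=\alpha=1$ is the total variation class.

If $\Lambda$ is replaced by $I_n$ in (c), part (a) gives the rate $(k/n)^2$. The singular values of $\Lambda$ lie in $[\sqrt{2/3},\sqrt2]$, so the two classes have the same metric entropy up to a constant change of radius. Yet at $k=n^{2/3}$ their variance estimation risks differ by a factor of about $n^{1/3}$.

## 6. Proofs

### 6.1. Standard facts

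We write $I(\cdot\,;\cdot)$ for mutual information. We use the chain rule, data processing, the joint convexity of KL and $W_2^2$, and the following facts.

**(F1)** $W_2^2(\rho,N(m,aI_n))\le2a\,\mathrm{KL}(\rho\,\|\,N(m,aI_n))$ (Talagrand, 1996).

**(F2)** $\mathrm{KL}(\rho*\gamma_a\,\|\,\rho'*\gamma_a)\le W_2^2(\rho,\rho')/(2a)$, by convexity.

**(F3)** If $W_2^2(\rho,Q)\le2C\,\mathrm{KL}(\rho\|Q)$ for all $\rho$, then $Q$ has Poincaré constant $C$ (Otto and Villani, 2000). In particular, (4) gives the constant 24.

**(F4)** The law $\gamma_a$ has Poincaré constant $a$. Poincaré constants add under convolution and are multiplied by $\lambda^2$ under $\lambda$-Lipschitz maps. They bound the operator norm of the covariance, and they imply exponential tails for Lipschitz functions (Ledoux, 2001). Consequently, if $\xi+\sqrt aZ$ has Poincaré constant $C$, then $\lambda\xi$ is diffuse whenever $\lambda^2\le1/C$.

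**(F5)** For testing between two dominated families, the infimum over tests of the sum of the two maximal error probabilities equals the supremum of the overlaps between finite mixtures from the two families (Le Cam, 1986, Chapter 16).

**(F6)** If $X,X'$ have covariances $\Gamma,\Gamma'$, then

$$\|\Gamma-\Gamma'\|_F\le(\|\Gamma\|_{op}^{1/2}+\|\Gamma'\|_{op}^{1/2})\,W_2(\mathcal L(X),\mathcal L(X')).$$

To see this, couple and center the vectors. Then write $\Gamma-\Gamma'=E(X-X')X^\top+EX'(X-X')^\top$ and apply Cauchy–Schwarz against a matrix of unit Frobenius norm.

### 6.2. Decomposition: Proof of Lemma 1

A *label* for $\vartheta\sim\nu$ is a finite-valued variable $T$ defined jointly with $\vartheta$. Write $\nu_T$ for the conditional law of $\vartheta$. For $\eta\ge0$ put

$$J(T)=\int_1^2I(T;\vartheta+\sqrt aZ)\,da,\qquad G_\eta(T)=J(T)-\eta I(T;\vartheta),\qquad D_\eta(\nu)=\sup_TG_\eta(T).$$

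A constant label shows that $D_\eta\ge0$. Let $H$ denote Shannon entropy, and set

$$F_\eta(\nu)=\int_1^2I(\vartheta;\vartheta+\sqrt aZ)\,da-\eta H(\nu).$$

This function is continuous on the simplex of laws on the given finite support. By the chain rule, $G_\eta(T)=F_\eta(\nu)-EF_\eta(\nu_T)$. Hence $F_\eta-D_\eta$ is the convex envelope of $F_\eta$, and the supremum is attained by Carathéodory's theorem. Convexity of the envelope gives, for every label,

$$ED_\eta(\nu_T)\le D_\eta(\nu)-G_\eta(T).\tag{8}$$

If $T$ maximizes $G_\eta$ and $0\le\eta'<\eta$, then

$$D_\eta(\nu_T)=0\ \text{ a.s.},\qquad(\eta-\eta')I(T;\vartheta)\le G_{\eta'}(T)\le D_{\eta'}(\nu).\tag{9}$$

**Lemma 4.** *If $D_{1/2}(\nu)=0$, then $\nu$ is regular.*

*Proof.* Let $Q=\nu*\gamma_2$ and $\nu'\ll\nu$. For small $\epsilon$, take a binary label that has probability $\epsilon$ of giving the conditional law $\nu'$. Then

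$$J(T)\ge\epsilon\,\mathrm{KL}(\nu'*\gamma_2\|Q),\qquad I(T;\vartheta)=\epsilon\,\mathrm{KL}(\nu'\|\nu)+O(\epsilon^2).$$

Letting $\epsilon\to0$ gives

$$\mathrm{KL}(\nu'*\gamma_2\|Q)\le\tfrac12\mathrm{KL}(\nu'\|\nu).\tag{10}$$

Now let $h=\mathrm{KL}(\rho\|Q)<\infty$ and $Y=\vartheta+\sqrt2Z$. Reweight the law of $(\vartheta,Y)$ by $(d\rho/dQ)(Y)$, and let $\nu_1$ be the new law of $\vartheta$. Under the reweighted law, $Y\sim\rho$ and

$$h=\mathrm{KL}(\nu_1\|\nu)+E\,\mathrm{KL}\big(\mathcal L(Y\mid\vartheta)\,\|\,N(\vartheta,2I_n)\big).$$

Put $\rho_1=\nu_1*\gamma_2$. By (F1), $W_2^2(\rho,\rho_1)\le4h$. By (10), $\mathrm{KL}(\rho_1\|Q)\le h/2$.

Repeating this step produces laws $\rho_j=\nu_j*\gamma_2$ with $W_2^2(\rho_j,\rho_{j+1})\le4h2^{-j}$ and $\mathrm{KL}(\nu_{j+1}\|\nu)\le h2^{-j}$. The support is finite, so $\rho_j\to Q$ in $W_2$. Therefore $W_2(\rho,Q)\le2\sqrt h/(1-2^{-1/2})\le\sqrt{48h}$. ∎

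A maximizing label depends on $\vartheta$ itself. The next lemma replaces it by an observable one.

**Lemma 5.** *Let $s\ge1$, $0\le\eta'<\eta$ and $X=\vartheta+s^{-1/2}Z$. There is a label $T'$, which is a randomized function of $X$, such that*

$$ED_\eta(\nu_{T'})\le\frac{2}{(\eta-\eta')\sqrt s}\,D_{\eta'}(\nu).$$

*Proof.* Let $T$ maximize $G_\eta$, and put $h=I(T;\vartheta)$. Draw $T'$ from the conditional law of $T$ given $X$, using independent randomization. Then $(T',X)$ and $(T,X)$ have the same law, so

$$I(T';\vartheta)+I(T';X\mid\vartheta)=I(T';X)=I(T;X)\le h.\tag{11}$$

Apply (F1) conditionally on $(T',\vartheta)$. This couples $X$ with a vector $X^\circ$ such that $X^\circ-\vartheta\sim\gamma_{1/s}$ is independent of $(T',\vartheta)$ and $E|X-X^\circ|^2\le2h/s$.

For $a\in[1,2]$ and $\delta=s^{-1/2}$, set

$$Y=X^\circ+\sqrt{a-1/s}\,Z_1,\qquad\tilde Y=Y+(X-X^\circ)+\sqrt\delta\,Z_2 .$$

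The pair $(T',Y)$ has the law of $(T',\vartheta+\sqrt aZ')$. The pair $(T',\tilde Y)$ has the law of $(T,\vartheta+\sqrt{a+\delta}\,Z')$. Moreover,

$$I(T';\tilde Y\mid Y)\le E\,\mathrm{KL}\big(\mathcal L(\tilde Y\mid T',Y)\,\|\,N(Y,\delta I_n)\big)\le\frac{E|X-X^\circ|^2}{2\delta}\le\delta h .$$

It follows that

$$I(T;\vartheta+\sqrt{a+\delta}\,Z')\le I(T';\vartheta+\sqrt aZ')+\delta h .$$

Integrate over $a\in[1,2]$. The omitted interval $[1,1+\delta]$ contributes at most $\delta h$ to $J(T)$, so $J(T)\le J(T')+2\delta h$. With (11), this gives $G_\eta(T')\ge D_\eta(\nu)-2\delta h$. Now apply (8) to $T'$, and bound $h$ by (9). ∎

*Proof of Lemma 1.* Put $s=144(k+1)^2$ and $\eta_j=j/(2k+2)$. Since $S=1+ks$, sufficiency allows us to generate from $X$, by independent randomization, the observations

$$X_0=\vartheta+Z_0,\qquad X_j=\vartheta+s^{-1/2}Z_j\quad(1\le j\le k).$$

Let $U_0$ be a support point of $\nu$ nearest to $X_0$. Then $|U_0-\vartheta|\le2|Z_0|$. Hence

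$$ED_0(\nu_{U_0})\le I(\vartheta;\vartheta+Z'\mid U_0)\le\tfrac12E|\vartheta-U_0|^2\le2n .$$

Given $U_{j-1}$, apply Lemma 5 to $\nu_{U_{j-1}}$ and $X_j$, with $(\eta',\eta)=(\eta_{j-1},\eta_j)$. Append the resulting label to $U_{j-1}$ to obtain $U_j$. The factor in Lemma 5 is $1/3$, so $U=U_k$ satisfies $ED_{\eta_k}(\nu_U)\le2ne^{-k}$.

Given $U$, let $T$ maximize $G_{1/2}$ for $\nu_U$. By (9) and Lemma 4, the laws $\nu_{U,T}$ are regular and

$$E\,\mathrm{KL}(\nu_{U,T}\|\nu_U)=I(T;\vartheta\mid U)\le4n(k+1)e^{-k}.$$

For each $u$, let $\nu_u^*$ be the law $\nu_{u,T}$ closest to $\nu_u$ in total variation. Pinsker's inequality completes the proof. ∎

### 6.3. Upper bound: Proof of Theorem 1

We first prove Proposition 1. Let $P_1$ denote the model with $\theta\sim\pi_1$ and variance 1. Let $P_0$ denote the model with $\theta\sim\pi_0$ and variance $\sigma^2=1+t$. Put $\epsilon=\sigma-1$.

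*Step 1: a small Gaussian vector nearly fits in $K$.* We claim that

$$E\operatorname{dist}(\epsilon Z,2K)\le4\sqrt{\ell+1}.\tag{12}$$

Let $r=2/\epsilon$, so that $r+2=\sigma r$. Define $g(z)=\operatorname{dist}(z,rK)$, $m=Eg(Z)$ and $f(y)=\operatorname{dist}(y,(r+1)K)$. Convexity and symmetry give, for $\theta\in K$,

$$f(\theta+z)\le g(z),\qquad f(\theta+\sigma z)\ge\operatorname{dist}(\sigma z,(r+2)K)=\sigma g(z).$$

Consider the test that chooses $P_0$ when $f(y)>(1+\epsilon/2)m$. Since $g$ is 1-Lipschitz, Gaussian concentration bounds each of its errors by $e^{-\epsilon^2m^2/16}$. The sum of the errors is at least the overlap, and hence at least $e^{-\ell}$. So $\epsilon m\le4\sqrt{\ell+1}$, which is (12).

*Step 2: splitting the data.* Take $k=\lceil10\ell\rceil$ in Lemma 1. Its error bound is then at most $e^{-\ell}/2$, and $S\le C\ell^3$. Put $\lambda=(2S)^{-1/2}\le1/5$ and

$$X=\lambda(y+Z_1),\qquad X'=\lambda(y-Z_1)+\sqrt{2-1/S}\,Z_2 .$$

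Under $P_1$, these are conditionally independent observations of $\vartheta=\lambda\theta$, with noise variances $1/S$ and 2. Obtain $U$ and $\nu_u^*$ from Lemma 1 under $P_1$, and put $Q_u=\nu_u^**\gamma_2$. Under $P_0$, compute $U$ from $X$ by the same rule.

Let $P^*$ be the law of a pair $(U,X')$ in which $U$ has its $P_1$-distribution and $X'$ has conditional law $Q_U$. It is within $e^{-\ell}/2$ in total variation of the $P_1$-law of $(U,X')$. Let $p^*$ and $p_0$ be the densities of $(U,X')$ under $P^*$ and $P_0$. By data processing,

$$\omega:=\int\min(p_0,p^*)\ge e^{-\ell}/2 .$$

Under $P_0$, put $N=y-\theta+Z_1\sim\gamma_{2+t}$ and $\kappa=t/(2+t)$. The vector $y-\theta-Z_1-\kappa N$ is independent of $(\theta,N)$ and has law $\gamma_{2+2\kappa}$. Consequently

$$X'=\zeta+\sqrt{2+t'}\,Z',\qquad\zeta=\lambda(\theta+\kappa N),\qquad t'=\kappa/S,\tag{13}$$

where $Z'$ is independent of $(\theta,N,U)$ under $P_0$.

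*Step 3: restricting to the overlap.* On the whole probability space of $P_0$, define

$$d\tilde P=\omega^{-1}\min\{1,(p^*/p_0)(U,X')\}\,dP_0 .$$

Write $\tilde E$ and $\tilde{\mathcal L}$ for expectations and laws under $\tilde P$, and put $L=\log(1/\omega)\le\ell+1$. Then

$$\mathrm{KL}(\tilde P\|P_0)\le L,\qquad\mathrm{KL}(\tilde{\mathcal L}(U,X')\|P^*)\le L .$$

The second bound, the chain rule and (4) give

$$\tilde E\,W_2^2(\tilde{\mathcal L}(X'\mid U),Q_U)\le48L.\tag{14}$$

The first bound, (13) and (F1), applied conditionally on $(U,\zeta)$, give

$$\tilde E\,W_2^2\big(\tilde{\mathcal L}(X'\mid U),\ \tilde{\mathcal L}(\zeta\mid U)*\gamma_{2+t'}\big)\le6L.\tag{15}$$

Next write $\kappa N=b\epsilon N_0$, where $N_0=N/\sqrt{2+t}$ and $b=(\sigma+1)/\sqrt{2+t}\le\sqrt2$. Since $\lambda(\theta+2bK)\subset K$, we have

$$\operatorname{dist}(\zeta,K)\le\operatorname{dist}(\epsilon N_0,2K).$$

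The right side is a 1-Lipschitz function of $N_0$. Under $P_0$ its variance is at most 1, and its mean is bounded by (12). Also, $W_2^2(\tilde{\mathcal L}(N_0),\gamma_1)\le2L$ by (F1). Therefore

$$\tilde E\operatorname{dist}(\zeta,K)^2\le C\ell.\tag{16}$$

Project $\zeta$ onto $K$ and combine (14)–(16). This yields a value $u$ and a law $\mu$ on $K$ for which

$$W_2(\mu*\gamma_{2+t'},Q_u)\le r_0:=C\sqrt\ell.\tag{17}$$

After an approximation in $W_2$ and an increase of $C$, we may take $\mu$ to be finitely supported.

*Step 4: making the second prior regular.* Let $\xi\sim\mu$, and let $T$ maximize $G_{1/2}$ for the law of $\xi/\sqrt{200}$. Put

$$h=I(T;\xi),\qquad w=E\,W_2^2(\mu_T*\gamma_{2+t'},Q_u).$$

Couple $\xi+\sqrt{2+t'}Z$ with $X^*\sim Q_u$ as in (17), and then generate $T$ from $\xi$ alone. We have $I(T;X^*)\le h$, so (4) gives $E\,W_2^2(\mathcal L(X^*\mid T),Q_u)\le48h$. The triangle inequality now yields

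$$w\le2r_0^2+96h .$$

On the other hand, $G_{1/2}(T)\ge0$. Together with (F2) and $t'\le1$, this gives

$$\frac h2\le I(T;\xi+\sqrt{200}\,Z)\le E\,\mathrm{KL}(\mu_T*\gamma_{200}\,\|\,Q_u*\gamma_{198-t'})\le\frac w{394}.$$

Thus $96h\le w/2$, and so $w\le4r_0^2$. Some value of $T$ therefore gives a law $\mu^*$ on $K$ with

$$W_2(\mu^**\gamma_{2+t'},Q_u)\le2r_0 .$$

By (9), Lemma 4 and (F3), $\mu^**\gamma_{400}$ has Poincaré constant 4800.

*Step 5: comparing covariances.* Let $\Sigma_0$ and $\Sigma_1$ be the covariances of $\mu^*$ and $\nu_u^*$. Their operator norms are bounded by absolute constants. By (F6),

$$\|\Sigma_1-\Sigma_0-t'I_n\|_F\le C_1\sqrt\ell,$$

where we may take $C_1\ge4800$. Multiply both random vectors by $(C_1\sqrt\ell)^{-1/2}$. They remain in $K$ and are diffuse by (F4). Hence

$$\tau(K)\ge\frac{t'}{C_1\sqrt\ell}\ge c\,t\,\ell^{-7/2}.$$

This proves Proposition 1. ∎

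*Proof of Theorem 1.* Let $\ell=4\log n$ and $t_*=C\ell^{7/2}\tau(K)$, with $C$ large. Take a grid of mesh $n^{-2}$ in $[1,2]$.

Consider grid points $v<v'$ with $v'-v>t_*$. Dividing the data by $\sqrt v$ keeps the mean in $K$. Proposition 1 and (F5) therefore give a test between the variances $v$ and $v'$ whose errors are at most $2n^{-4}$, uniformly over $K$. Let $\hat\sigma^2$ be the smallest grid point that wins all its tests, and put $\hat\sigma^2=1$ if there is none.

Let $v$ be a grid point nearest to $\sigma^2$. Replacing $\sigma^2$ by $v$ changes the law of $y$ by at most $Cn^{-3/2}$ in total variation. By a union bound, $v$ wins all its tests with probability at least $1-Cn^{-3/2}$. On that event, $|\hat\sigma^2-v|\le t_*$. The risk is thus at most $(t_*+n^{-2})^2+Cn^{-3/2}$. Since $\tau(K)\ge n^{-1/2}$, the theorem follows. ∎

### 6.4. Lower bound: Proof of Theorem 2

*Proof of Lemma 2.* Starting from $x_j(0)=j^2$, solve

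$$\dot x_j=w_j(x):=\prod_{i\ne j}\frac{x_i}{x_i-x_j}.$$

The $w_j$ are the Lagrange weights for evaluating a polynomial of degree less than $N$ at zero. This gives the stated identities. At the initial point,

$$|w_j|=\frac{2(N!)^2}{(N-j)!\,(N+j)!}\le2 .$$

Therefore, on the box $\max_i|x_i-i^2|\le1/4$,

$$|w_j|\le2\prod_i\Big(1+\frac1{4i^2}\Big)\prod_{i\ne j}\Big(1-\frac1{2|i^2-j^2|}\Big)^{-1}\le2e^{\pi^2/24+\pi^2/3}<100 .$$

The solution thus exists and stays in the box up to time $1/400$ in both directions. ∎

*Proof of Lemma 3.* Start with $\Psi_1(x)=x$, for which $E\|\Psi_1\|^2\le n$. Suppose that $\Psi_m$ is given. For smooth Lipschitz tensor fields $h$ of order $m$, the Poincaré inequality gives

$$|E\langle\Psi_m-c_m,h(X)\rangle|\le(E\|\Psi_m\|^2)^{1/2}(E\|\nabla h(X)\|^2)^{1/2}.$$

By the Riesz representation theorem, there is $\Psi_{m+1}$ with $E\|\Psi_{m+1}\|^2\le E\|\Psi_m\|^2$ and

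$$E\langle\Psi_m-c_m,h(X)\rangle=E\langle\Psi_{m+1},\nabla h(X)\rangle\quad\text{for all such }h.\tag{18}$$

If $\Psi_m(-x)=(-1)^m\Psi_m(x)$, the symmetry of $X$ shows that $(-1)^{m+1}\Psi_{m+1}(-x)$ also satisfies (18). Averaging the two solutions gives $\Psi_{m+1}$ the parity $(-1)^{m+1}$. Hence the odd $c_m$ vanish.

Taking $h$ linear and $m=1$ in (18) gives $c_2=\operatorname{Cov}(X)$. Taking $h=\nabla^mg$ successively gives the expansion. ∎

*Proof of Proposition 2.* For $i=0,1$, let $\xi^{(i)}\in K$ be diffuse with covariance $\Sigma_i$. Let $X^{(i)}$ be half the difference of two independent copies of $\xi^{(i)}+Z$. It is symmetric, has Poincaré constant 1, and has covariance $(\Sigma_i+I_n)/2$. It is also the sum of a vector in $K$ and an independent $\gamma_{1/2}$ vector.

Take $N=\lceil\log n\rceil$ in Lemma 2. Put $b=1/(16N^4)$ and $s_j(u)=\sqrt{b\,x_j(u)}$. Then

$$\sum_js_j\le\tfrac12,\qquad s_j^2\le\frac1{12N^2},\qquad\sum_js_j(u)^2=q+bu,\qquad q:=b\sum_jj^2\le\frac1{16N}.$$

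Using independent copies $X_j^{(i)}$, define for $0\le u\le1/400$

$$Y_u=\sum_js_j(u)X_j^{(1)}+\sum_js_j(-u)X_j^{(0)}+\Big((1-q)I_n-\frac{bu}2\Delta\Big)^{1/2}Z'.$$

The last matrix is positive definite, because $0\preceq\Sigma_i\preceq I_n$ implies $\|\Delta\|_{op}\le2$. The Gaussian parts of the $X_j^{(i)}$ contribute total covariance $qI_n$. Hence $Y_u+Z$ is the sum of a vector in $K$ and independent noise with covariance $2I_n-bu\Delta/2$. At $u=0$ and $u=1/400$, these are mixtures of the required form.

Fix a measurable $\phi$ with values in $[0,1]$, and let $g(x)=E\phi(x+Z)$. Parseval's identity for Hermite polynomials gives $\|\nabla^mg(x)\|^2\le m!$ for all $x$.

Apply Lemma 3 with $M=2N+2$ to $X_j^{(1)}$, conditionally on the other summands. This gives

$$E\langle X_j^{(1)},\nabla g(Y_u)\rangle=\sum_{i=0}^{N-1}s_j^{2i+1}\langle c_{2i+2},E\nabla^{2i+2}g(Y_u)\rangle+e_j,\qquad|e_j|\le s_j^{2N+1}\sqrt{n(2N+2)!}\,.$$

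Multiply by $\dot s_j=b\dot x_j/(2s_j)$ and sum over $j$. By Lemma 2, all terms with $i\ge1$ cancel. What remains is $\frac b4\langle\Sigma_1+I_n,E\nabla^2g(Y_u)\rangle$, plus an error of size at most

$$50bN(12N^2)^{-N}\sqrt n\,(4N)^{N+1}=200bN^2\sqrt n\,(3N)^{-N}\le200b .$$

The second sum in $Y_u$ is handled in the same way, with the opposite sign. By the heat equation, the Gaussian term contributes $-\frac b4\langle\Delta,E\nabla^2g(Y_u)\rangle$. Altogether,

$$\Big|\frac d{du}Eg(Y_u)\Big|\le\frac b4\big|\langle\Sigma_1-\Sigma_0-\Delta,E\nabla^2g(Y_u)\rangle\big|+400b\le401b .$$

Integrating over $[0,1/400]$ and taking the supremum over $\phi$ bounds the total variation distance by $2b\le1/2$. ∎

*Proof of Theorem 2.* Choose $t\ge\tau(K)/2$ admissible in (2), and apply Proposition 2 with $\Delta=tI_n$. The variances $2$ and $2-\varepsilon_nt$ lie in $[1,2]$, and the corresponding mixtures have overlap at least $1/2$. Le Cam's two-point argument gives $R(K)\ge(\varepsilon_nt)^2/16$. ∎

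### 6.5. Proofs for Sections 4 and 5

*Proof of (6).* Let $\xi\in K$ be diffuse, and put $X=\xi+Z$. Let $\hat\theta=\hat\theta(X+Z')$ have maximal risk $M$ over $K$, and put $h_i(x)=E\hat\theta_i(x+Z')$.

Bessel's inequality gives $|\nabla h_i(x)|^2\le\operatorname{Var}\hat\theta_i(x+Z')$. By the Poincaré inequality, it follows that

$$\operatorname{Var}\hat\theta_i\le3E\operatorname{Var}(\hat\theta_i\mid X)\le3E(\hat\theta_i-\xi_i)^2 .$$

Hence $\operatorname{tr}\operatorname{Cov}\xi\le(1+\sqrt3)^2M\le8M$. Now use (5) with $A=I_n/n$. ∎

*Proof of Corollary 1.* By (3), it suffices to evaluate $\tau(K)$. We take $n$ large and begin with three tools.

First, let $\xi$ be diffuse, let $e$ be a unit vector, and put $x=\langle e,\xi-E\xi\rangle$. By (F4) and the symmetry of $Z$,

$$P(|x|>r)\le Ce^{-cr},\qquad\text{and hence}\qquad Ex^2\le C\log^2n\;E\min(x^2,1)+n^{-1}.\tag{19}$$

Second, let $\Phi$ be a function of a standard normal vector with $|\Phi|\le Cn$. Suppose that $\Phi$ is 1-Lipschitz and $K$-valued on a set of probability at least $1-n^{-10}$. Extend it from that set by Kirszbraun's theorem, and project onto $K\cap\{|x|\le Cn\}$. The result is diffuse. Thus $\operatorname{Cov}\Phi$ is within $o(1)$ of $\mathcal C(K)$ in Frobenius norm.

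Third, for $\sqrt n\le k\le n$ and $\rho=k/n$, we construct a sparse vector. Let $g,h$ be independent standard normal vectors, and choose $u$ with $P(|h_1|>u)=\rho$. Set

$$m_i=\min\{(|h_i|-u)_+,1\},\qquad\mathbf a_i=m_i\max\{-1,\min(g_i,1)\}.$$

The vector $\mathbf a$ is a $\sqrt2$-Lipschitz function of $(g,h)$. With probability at least $1-e^{-k/3}$, at most $2k$ of the $m_i$ are nonzero. Also $u\le C\sqrt{\log n}$ and $P(m_1\ge1/(1+u))\ge c\rho$. Therefore

$$\operatorname{Cov}\mathbf a=vI_n,\qquad v\ge c\rho/\log n,\qquad c\rho/\log n\le Em_1\le\rho .$$

(a) The upper bound follows from (5) with $A=I_n/n$, from (19), and from $\xi-E\xi\in2K$.

For the lower bound, take $\theta\in K$. Let $b_1\ge\dots\ge b_n$ be the ordered values of $\min(|\theta_i|,1)$. Some $k$ satisfies $kb_k^2\ge\sum_ib_i^2/(1+\log n)$. If $k<\sqrt n$, the bound $\tau\ge n^{-1/2}$ suffices. Otherwise, $b_k\mathbf a/2$ lies in $K$ whenever it has at most $2k$ nonzero coordinates. The second tool, with $\Sigma_0=0$, gives $\tau\ge ckb_k^2/(n\log n)$.

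(b) Put $\delta=m^{-\alpha}$. The class contains the ball $\{(n^{-1}\sum|\theta(x)|^p)^{1/p}\le\delta/2\}$, so the lower bound follows from (a).

For the upper bound, choose $n'\ge n/3$ disjoint pairs of neighbors along the first axis. Let $n'A$ be the orthogonal projection onto their differences. Now use (5), (19) and the inequality $\min(x^2,1)\le|x|^{\min(p,2)}$. They give

$$\tau\le Cn^{-1/2}+C\delta^{\min(p,2)}\log^2n .$$

(c) For the upper bound, take $A=\Lambda^{-1}B\Lambda^{-1}/\|B\|_F^2$. Then $\operatorname{tr}A=1$ and $\|A\|_F\le Cn^{-1/2}$. If $\xi=\Lambda\beta\in K$ is diffuse and $\bar\beta=\beta-E\beta$, then

$$\operatorname{tr}(A\operatorname{Cov}\xi)=E\bar\beta^\top B\bar\beta/\|B\|_F^2 .$$

We have $\|\bar\beta\|_1\le2k$. The rows of $\Lambda^{-1}$ are unit vectors, so (19) gives $\|\bar\beta\|_\infty\le C\log n$ outside an event of probability $n^{-10}$. Outside this event, $\bar\beta/(C\log n)$ is a convex combination of vectors in $\{0,\pm1\}^n$ with at most $k$ nonzero entries.

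For two such vectors, (7) gives $|x^\top Bx'|\le Ck\sqrt{\rho\log n}$. Since $\|B\|_F^2=(n-1)/64$, (5) yields

$$\tau\le Cn^{-1/2}+C\rho^{3/2}\log^{5/2}n .$$

For the lower bound, put

$$\mathbf M=\operatorname{diag}(m_i),\qquad\mathbf b=\rho^{-1/2}\mathbf MB\mathbf a,\qquad\chi=\rho^{-1/2}Em_1,\qquad\beta_\pm=\mathbf a\pm(\chi\mathbf a+\mathbf b).$$

These vectors are centered. By independence and the zero diagonal of $B$, we have $E\mathbf a\mathbf b^\top=\chi vB$. Hence

$$\operatorname{Cov}(\Lambda\beta_+)-\operatorname{Cov}(\Lambda\beta_-)=4\chi v\,\Lambda(I_n+B)\Lambda=4\chi vI_n .$$

Let $\mathcal E$ be the event that at most $2k$ of the $m_i$ are nonzero and $\|B\mathbf a\|_\infty\le C\sqrt{\rho\log n}$. Hoeffding's inequality, applied conditionally on $h$, gives $P(\mathcal E)\ge1-n^{-10}$. On $\mathcal E$ we have $\|\beta_\pm\|_1\le Ck\sqrt{\log n}$.

For two points of $\mathcal E$,

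$$\mathbf b-\mathbf b'=\rho^{-1/2}\{(\mathbf M-\mathbf M')B\mathbf a+\mathbf M'B(\mathbf a-\mathbf a')\}.$$

Bound the first term using $\|B\mathbf a\|_\infty$. Bound the second using (7) on the union of the two supports. This shows that $\beta_\pm$ are $C\sqrt{\log n}$-Lipschitz on $\mathcal E$. The second tool therefore applies to $c\Lambda\beta_\pm/\sqrt{\log n}$, and gives

$$\tau\ge c\chi v/\log n\ge c\rho^{3/2}/\log^3n .\qquad∎$$

## References

Anantharam, V., Gohari, A., Kamath, S. and Nair, C. (2013). On maximal correlation, hypercontractivity, and the data processing inequality studied by Erkip and Cover. arXiv:1304.6133.

Aronow, P. M. and Lopatto, P. (2026). Nearly-minimax variance estimation under rough random design. arXiv:2607.13170.

Cai, T. T., Levine, M. and Wang, L. (2009). Variance function estimation in multivariate nonparametric regression with fixed design. *J. Multivariate Anal.* **100** 126–136.

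Comminges, L., Collier, O., Ndaoud, M. and Tsybakov, A. B. (2021). Adaptive robust estimation in sparse vector model. *Ann. Statist.* **49** 1347–1377.

Courtade, T. A., Fathi, M. and Pananjady, A. (2019). Existence of Stein kernels under a spectral gap, and discrepancy bounds. *Ann. Inst. H. Poincaré Probab. Statist.* **55** 777–790.

Dicker, L. H. (2014). Variance estimation in high-dimensional linear models. *Biometrika* **101** 269–284.

Dobriban, E., Mukherjee, R., Robins, J. M. and Wang, Z. (2026). Improved variance estimation in homoskedastic nonparametric random-design regression via a two-scale approach. arXiv:2609.08783.

Donoho, D. L. and Liu, R. C. (1991). Geometrizing rates of convergence, III. *Ann. Statist.* **19** 668–701.

El Alaoui, A. and Montanari, A. (2022). An information-theoretic view of stochastic localization. *IEEE Trans. Inform. Theory* **68** 7423–7426.

Eldan, R. (2020). Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. *Probab. Theory Related Fields* **176** 737–755.

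Fathi, M. (2021). Higher-order Stein kernels for Gaussian approximation. *Studia Math.* **256** 241–258.

Hall, P. and Carroll, R. J. (1989). Variance function estimation in regression: The effect of estimating the mean. *J. Roy. Statist. Soc. Ser. B* **51** 3–14.

Klartag, B. and Ordentlich, O. (2024). The strong data processing inequality under the heat flow. arXiv:2406.03427.

Kotekal, S. (2024). Variance estimation in compound decision theory under boundedness. *Adv. Neural Inf. Process. Syst.* **37**.

Le Cam, L. (1986). *Asymptotic Methods in Statistical Decision Theory.* Springer, New York.

Ledoux, M. (2001). *The Concentration of Measure Phenomenon.* Amer. Math. Soc., Providence.

Neykov, M. (2023). On the minimax rate of the Gaussian sequence model under bounded convex constraints. *IEEE Trans. Inform. Theory* **69** 1244–1260.

Otto, F. and Villani, C. (2000). Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *J. Funct. Anal.* **173** 361–400.

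Polyanskiy, Y. and Wu, Y. (2016). Wasserstein continuity of entropy and outer bounds for interference channels. *IEEE Trans. Inform. Theory* **62** 3992–4002.

Shen, Y., Gao, C., Witten, D. and Han, F. (2020). Optimal estimation of variance in nonparametric regression with random design. *Ann. Statist.* **48** 3589–3618.

Shen, Z. (2026). A statistical theory for blind denoising: Minimax estimation of the noise level from a single sample. arXiv:2609.33008.

Talagrand, M. (1996). Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.* **6** 587–600.

Tishby, N., Pereira, F. C. and Bialek, W. (1999). The information bottleneck method. *Proc. 37th Allerton Conference* 368–377.

Wang, L., Brown, L. D., Cai, T. T. and Levine, M. (2008). Effect of mean on variance function estimation in nonparametric regression. *Ann. Statist.* **36** 646–664.

Witsenhausen, H. S. and Wyner, A. D. (1975). A conditional entropy bound for a pair of discrete random variables. *IEEE Trans. Inform. Theory* **21** 493–501.
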